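\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prp}[Def]{Proposition}
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{Corollary}[Def]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\V}{\mathcal{V}}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\codim}{codim}

\title{The Necessity of the Petrovsky Condition \\
for Lacunas of Hyperbolic Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The lacunas of scalar hyperbolic operators with constant coefficients are
studied without any assumption on multiple characteristics. It is shown that
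in at most five variables, every lacuna satisfies Petrovsky's topological
condition. More generally, this holds for the $k^{\text{th}}$ power of a
hyperbolic operator in $n \leq 2k+3$ variables. We attach a module over the
Weyl algebra to the lacuna and estimate its support by Hodge theory.
Counterexamples are constructed for all $n \geq 2k+4$.
\end{abstract}

\tableofcontents

\section{Introduction} \label{sec1}

In three space dimensions, a sharp light signal leaves nothing behind: the
retarded fundamental solution of the wave equation vanishes inside the light
cone. For a general hyperbolic operator with constant coefficients, the wave
front divides the propagation cone into several regions. Such a region is
called a lacuna if the fundamental solution is smooth up to its boundary, and
a strong lacuna if the fundamental solution vanishes there.
Petrovsky~\cite{P} found a topological explanation of this phenomenon, namely
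the vanishing of a homology class in a complex hyperplane section. Atiyah,
Bott and G{\aa}rding~\cite{ABG1, ABG2} extended his theory to operators with
multiple characteristics and showed that the Petrovsky condition always
produces a lacuna. The converse is more delicate, because a given operator
detects only part of the homology. This leaves the question whether every
lacuna of the operator has a topological origin.

We here determine the dimensions in which this is the case. In at most five
variables, every lacuna of every hyperbolic operator satisfies the Petrovsky
condition. In six variables the statement fails, already for an irreducible
operator of third order. For $k^{\text{th}}$ powers, the answer is
affirmative precisely when the number $n$ of variables satisfies
\[ n \;\leq\; 2k+3 \:. \]
The characteristic variety may have arbitrary singularities, the order of the
operator is unrestricted, and lower order terms are allowed.

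Earlier converse theorems ask for more than a single lacuna, or else restrict
the characteristic variety. Petrovsky~\cite{P} considered nonsingular
varieties and lacunas which persist under perturbations of the operator
(see~\cite{V} for later developments based on Picard--Lefschetz theory).
In~\cite{ABG2}, necessity is proved for regions which are lacunas for all
powers of the operator, or for one sufficiently high power. The tool is
Grothendieck's theorem that the cohomology of an affine variety is represented
by rational forms. Inserting the bound on pole orders due to Deligne and
Dimca~\cite{DD} into this argument, one sees that any power $k \geq n-1$ is
high enough. For $n \leq 3$ the hyperplane sections are points or punctured
lines, and $k=1$ suffices. We are not aware of a previous result for general
operators in four or five variables, nor of a determination of the optimal
power. In a different direction, Wei~\cite{W} recently proved that the
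normalized fundamental solutions of the powers $k \geq 4096\, n^2$ are
positive inside the propagation cone. This excludes strong lacunas for those
powers, but does not concern small powers.

Our proof uses the standard fact that a real subspace of a Hodge structure
which contains half of the Hodge filtration is the whole space. We apply it
along the singular strata of the characteristic variety, using Saito's theory
of mixed Hodge modules~\cite{S1, S2, S3}. This gives the result for
$n \leq 2k+2$. In the last dimension $n=2k+3$, contributions from isolated
singular directions survive, and they are excluded with the help of the weight
filtration.

Section~\ref{sec2} recalls the notion of a lacuna and states the results.
In Section~\ref{sec3} we introduce the module of a lacuna and derive the main
theorem from an estimate for its support. This estimate is proved in
Sections~\ref{sec4} and~\ref{sec5}, which contain the microlocal and the Hodge
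theoretic part of the argument. Section~\ref{sec6} gives the counterexamples.

\section{Lacunas and the Petrovsky Condition} \label{sec2}

Let $P$ be a polynomial of degree $m \geq 1$ in $n \geq 2$ variables with
principal part $a$, and set $D=-i\partial$. We assume that $P$ is
\emph{hyperbolic} with respect to $\vartheta \in \R^n$. This means that
$a(\vartheta) \neq 0$ and that for some $t_0 \geq 0$,
\begin{equation} \label{hyp}
P(\xi - i t \vartheta) \;\neq\; 0 \qquad
\text{for all $\xi \in \R^n$ and $t>t_0$}\:.
\end{equation}
The following background is taken from~\cite{ABG1}. The polynomial $a$
satisfies~\eqref{hyp} with $t_0=0$. The component $\Gamma$ of
$\{\xi \in \R^n \,|\, a(\xi) \neq 0\}$ which contains $\vartheta$ is a convex
cone, and
\begin{equation} \label{tube}
|a(\xi - i \eta)| \;\geq\; |a(\eta)| \;>\; 0 \qquad
\text{on the tube } T \;=\; \R^n - i \Gamma \:.
\end{equation}
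The fundamental solution $E(P)$ is defined by the requirement that
\begin{equation} \label{Edef}
e^{-t \, x \cdot \vartheta}\, E(P) \quad \text{has the Fourier transform}
\quad P(\xi - i t \vartheta)^{-1} \qquad (t>t_0)\:.
\end{equation}
It is supported in the propagation cone
\[ K \;=\; K(a) \;=\; \{ x \in \R^n \:|\: x \cdot \eta \geq 0
\text{ for all } \eta \in \Gamma \} \:. \]
For real $\xi \neq 0$, the first non-vanishing homogeneous term $a_\xi$ of the
Taylor expansion of $a$ at $\xi$ is again hyperbolic. The union $W$ of the
cones $K(a_\xi)$ is the \emph{wave front surface}. It is a closed, nowhere
dense cone which contains the origin and the boundary of $K$, and it is the
same for all powers of $a$. The distribution $E(a^l)$ is homogeneous of degree
$lm-n$ and is real analytic outside $W$.

\begin{Def} {\bf (Lacuna)} \label{deflacuna}
A connected component $\Lambda \subset K$ of $\R^n \setminus W$ is a
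{\bf lacuna} of $P$ if $E(P)$ coincides on $\Lambda$ with a function in
$C^\infty(\R^n)$.
\end{Def}

This is what is often called a weak lacuna. Our arguments use only that the
derivatives of $E(P)$ on $\Lambda$ stay bounded near the origin.

To recall the Petrovsky condition, let $A \subset \C^n$ be the zero set of
$a$. For $x \in \Lambda$, let $X$ be the complex hyperplane
$\{x \cdot \zeta = 0\}$, and denote the corresponding projective varieties by
$A^*$ and $X^*$. Since $x \notin W$, the real unit sphere can be pushed off
$A$ by a map $\xi \mapsto \xi - i v(\xi)$, where $v(\xi)$ is a small real
vector in $X$ which lies in the hyperbolicity cone of $a_\xi$. After orienting
its two halves according to the sign of $x \cdot \xi$, the image defines a
relative cycle in projective space. Its boundary is the Petrovsky class
\[ \beta(x) \;\in\; H_{n-2}(X^* \setminus A^*;\, \C) \:. \]
One calls $\Lambda$ a \emph{Petrovsky lacuna} if $\beta(x)=0$. We shall use
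this notion only through the following theorem from~\cite{ABG1, ABG2}.

\begin{Thm} {\bf (Atiyah, Bott and G{\aa}rding)} \label{thmABG}
A component $\Lambda \subset K$ of $\R^n \setminus W$ is a Petrovsky lacuna if
and only if for every $l \geq 1$, the distribution $E(a^l)$ coincides on
$\Lambda$ with a polynomial. In this case, $\Lambda$ is a lacuna of every
hyperbolic polynomial whose principal part is a power of $a$.
\end{Thm}

Here are our results.

\begin{Thm} {\bf (Necessity of the Petrovsky condition)} \label{thmmain}
Let $P$ be a hyperbolic polynomial in $n$ variables, and let $k \geq 1$ be an
integer such that every irreducible factor of its principal part occurs with
multiplicity at least $k$. If
\[ n \;\leq\; 2k+3 \:, \]
then every lacuna of $P$ is a Petrovsky lacuna.
\end{Thm}

\begin{Thm} {\bf (Optimality)} \label{thmsharp}
For every $k \geq 1$ and $n \geq 2k+4$ there is a homogeneous hyperbolic
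polynomial $a$ in $n$ variables such that $a^k$ has a strong lacuna which is
not a Petrovsky lacuna. For $n=2k+4$, one can choose $a$ as an irreducible
cubic.
\end{Thm}

The choice $k=1$ is always possible in Theorem~\ref{thmmain}. Together with
Theorem~\ref{thmABG}, this gives the following.

\begin{Corollary} \label{corfive}
In at most five variables, the lacunas of a hyperbolic polynomial are exactly
its Petrovsky lacunas. In particular, they do not depend on the lower order
terms and do not change when the polynomial is replaced by one of its powers.
\end{Corollary}

We first remove the lower order terms by a scaling argument.

\begin{Lemma} \label{lemmascale}
If $\Lambda$ is a lacuna of $P$, then $D^\nu E(a)=0$ on $\Lambda$ for every
multi-index $\nu$ with $|\nu|>m-n$.
\end{Lemma}

\begin{proof}
For small $\lambda>0$ we set
\[ P_\lambda(\zeta) \;=\; \lambda^m\, P(\zeta/\lambda)\:, \qquad
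E_\lambda(x) \;=\; \lambda^{n-m}\, E(P)(\lambda x)\:. \]
By~\eqref{Edef}, the Fourier transform of $e^{-x \cdot \vartheta} E_\lambda$
is $P_\lambda(\xi - i \vartheta)^{-1}$. The polynomial
$\tau \mapsto P(\xi + \tau \vartheta)$ has the leading coefficient
$a(\vartheta)$, and by~\eqref{hyp} its roots satisfy
$\operatorname{Im} \tau \geq -t_0$. Hence
\[ |P_\lambda(\xi - i \vartheta)| \;\geq\;
|a(\vartheta)|\, (1-\lambda t_0)^m \:. \]
Since $P_\lambda \rightarrow a$ pointwise, dominated convergence shows that
$E_\lambda \rightarrow E(a)$ in the sense of distributions as
$\lambda \searrow 0$. On the other hand, on the cone $\Lambda$ we have
\[ D^\nu E_\lambda(x) \;=\;
\lambda^{n-m+|\nu|}\, \big(D^\nu E(P)\big)(\lambda x) \:, \]
and for $|\nu|>m-n$ this tends to zero locally uniformly.
\end{proof}

\section{The Module of a Lacuna, Proof of the Main Theorem} \label{sec3}

In this section and the next two, $P$ and $k$ are as in
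Theorem~\ref{thmmain} and $\Lambda$ is a lacuna of $P$. The dimension
$n \geq 2$ is arbitrary unless stated otherwise. We let $f$ be the product of
the distinct irreducible factors of $a$, so that $f^k$ divides $a$.

The idea is to consider the fundamental solutions of all powers of $a$
simultaneously. Let
$\D=\C\langle \zeta_1, \ldots, \zeta_n, \partial_1, \ldots, \partial_n \rangle$
be the Weyl algebra, and let
\[ M \;=\; \C[\zeta][1/a] \]
be the $\D$-module of rational functions with poles along $A$. It is regular
holonomic and in particular has finite length (see~\cite{HTT}). We identify
$\D$-modules with the corresponding algebraic sheaves on $\C^n$, so that
supports are meant in the algebraic sense.

By~\eqref{tube}, every $g \in M$ is holomorphic on $T$ and has a tempered
boundary value
\[ b(g)(\xi) \;=\; \lim_{\varepsilon \searrow 0}
g(\xi - i \varepsilon \vartheta) \:. \]
We denote the inverse Fourier transform of $b(g)$ by $E_g$. Then
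\begin{equation} \label{rules}
E_{1/a^l} \;=\; E(a^l)\:, \qquad E_{\zeta_j g} \;=\; D_j E_g\:, \qquad
E_{\partial_j g} \;=\; -i x_j\, E_g\:.
\end{equation}
In particular, every $E_g$ is real analytic on $\Lambda$.

\begin{Def} {\bf (Module of a lacuna)} \label{defmodule}
We set
\[ N \;=\; \{ g \in M \:|\: E_g = 0 \text{ on } \Lambda \} \qquad
\text{and} \qquad Q \;=\; M/N\:. \]
\end{Def}

According to~\eqref{rules}, $N$ is a $\D$-submodule. The Euler operator
$\sum_j \zeta_j \partial_j$ is diagonalizable on $M$ with integer eigenvalues.
The same is therefore true on every submodule and quotient. We refer to its
eigenvectors as homogeneous elements.

\begin{Lemma} \label{lemmabasic}
The modules $N$ and $Q$ have the following properties.
\begin{description}
\item[(a)] On $\C^n \setminus \{0\}$, the sheaf $N$ contains $f^{-k}\, \Oc$.
\item[(b)] For every $v \in \C^n \setminus \{0\}$, the operator
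$\partial_v = \sum_j v_j \partial_j$ is injective on $Q$.
\item[(c)] If $\supp Q \subset \{0\}$, then $\Lambda$ is a Petrovsky lacuna.
\end{description}
\end{Lemma}

\begin{proof}
By Lemma~\ref{lemmascale} and~\eqref{rules}, we have $\zeta^\nu/a \in N$ for
all large $|\nu|$. These monomials have no common zero outside the origin.
Thus $N$ contains $a^{-1} \Oc \supset f^{-k} \Oc$ there, proving~(a).

If $\partial_v g \in N$, then $(x \cdot v)\, E_g=0$ on $\Lambda$. As $E_g$ is
continuous on $\Lambda$, it follows that $g \in N$. This gives~(b).

In the situation of~(c), for every $l$ we have $\zeta^\nu/a^l \in N$ if
$|\nu|$ is large enough. Hence all derivatives of $E(a^l)$ of high order
vanish on the connected set $\Lambda$, and Theorem~\ref{thmABG} applies.
\end{proof}

Property~(a) refers only to poles of order at most $k$. The following
proposition says that it nevertheless forces $Q$ to have small support. Its
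proof is postponed to Section~\ref{sec5}.

\begin{Prp} {\bf (Support estimate)} \label{prpsupport}
There is a finite filtration by $\D$-submodules
\[ 0 \;=\; Q_{n+1} \;\subset\; Q_{n+2} \;\subset\; \cdots \;\subset\; Q \]
such that every quotient $Q_w/Q_{w-1}$ is semisimple. If a simple summand of
$Q_w/Q_{w-1}$ has support $Z \neq \{0\}$, then $Z$ lies in the singular locus
of $A$, and
\begin{equation} \label{codim}
\codim Z \;\geq\; 2k + (w-n)\:.
\end{equation}
\end{Prp}

For $n \leq 2k+2$, this shows at once that $Q$ is supported at the origin.
In the remaining dimension $n=2k+3$, it leaves room for summands supported on
a curve. They can occur only at the bottom of the filtration, where they are
submodules of $Q$. We therefore need one more lemma.

\begin{Lemma} \label{lemmaline}
The module $Q$ has no simple submodule with one-dimensional support.
\end{Lemma}

\begin{proof}
Suppose that $S$ is such a submodule. Its support is irreducible, and it is a
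cone because $S$ is spanned by homogeneous elements. Thus it is a line through
the origin. After a complex linear change of coordinates, this line is the
$\zeta_1$-axis.

Every element of $S$ is annihilated by a power of the ideal
$(\zeta_2, \ldots, \zeta_n)$. Multiplying a non-zero homogeneous element by a
suitable monomial, we obtain a homogeneous $s \neq 0$ in
\[ S_0 \;=\; \{ s \in S \:|\: \zeta_2 s = \cdots = \zeta_n s = 0 \}\:. \]
For $j \geq 2$ we have $\zeta_j \partial_j s = -s$. Therefore
\[ \zeta_1 \partial_1 s \;=\; r s \qquad \text{for an integer $r$}\:. \]
The operators $\zeta_1$ and $\partial_1$ preserve $S_0$, and they raise and
lower the eigenvalue $r$ by one, respectively. By Lemma~\ref{lemmabasic}~(b),
$\partial_1$ is injective on $S_0$. The operator $\zeta_1$ is injective on
$S_0$ as well. Indeed, a non-zero element of its kernel would be annihilated
by all the coordinates. It would generate $S$, and $S$ would be supported at
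the origin.

Applying a power of $\zeta_1$ or of $\partial_1$ to $s$, we thus find a
non-zero $s' \in S_0$ with $\zeta_1 \partial_1 s' = 0$. This contradicts the
injectivity of the two operators.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmmain}]
Let $n \leq 2k+3$, and consider a simple summand of $Q_w/Q_{w-1}$ with support
$Z \neq \{0\}$. Since $Z$ is a cone, $\codim Z \leq n-1 \leq 2k+2$. Comparing
with~\eqref{codim} and using that $w \geq n+2$, we conclude that
\[ w \;=\; n+2 \qquad \text{and} \qquad \dim Z \;=\; 1\:. \]
As $Q_{n+1}=0$, the summand is a submodule of $Q$, in contradiction to
Lemma~\ref{lemmaline}. Hence all composition factors of $Q$ are supported at
the origin, and Lemma~\ref{lemmabasic}~(c) gives the result.
\end{proof}

If $A^*$ is nonsingular, Proposition~\ref{prpsupport} yields
$\supp Q \subset \{0\}$ for all $n$ and $k$. So in Petrovsky's original
setting, the necessity of his condition follows with no restriction on the
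dimension. The bound $n \leq 2k+3$ is an effect of the singularities of the
characteristic variety.

\section{Invariance under Complex Conjugation} \label{sec4}

We now show that $N$ is real in a topological sense. This refers to the real
structure on the sheaf of solutions of $M$, and not to conjugating the
coefficients of rational functions.

Let $j$ be the inclusion of $U=\C^n \setminus A$ into $\C^n$. For a regular
holonomic $\D$-module $M'$, we denote its complex of holomorphic solutions by
\[ \Sol M' \;=\; R\mathcal{H}om_{\D}(M', \Oc^{\mathrm{an}}) \:. \]
By the Riemann--Hilbert correspondence~\cite[Chapter~7]{HTT}, the functor
$M' \mapsto (\Sol M')[n]$ is an anti-equivalence from regular holonomic
modules to algebraically constructible perverse sheaves. One has
\begin{equation} \label{SolM}
\Sol M \;=\; j_!\, \C_U \:,
\end{equation}
where the constant section $1$ over an open subset of $U$ corresponds to the
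inclusion of $M$ into the holomorphic functions on that subset.

The submodules $M' \subset M$ thus correspond to the quotients of the perverse
sheaf $j_! \C_U[n]$. Since $j_! \C_U = j_! \R_U \otimes \C$, complex
conjugation acts on these quotients. We obtain an involution
$M' \mapsto \overline{M'}$ of the lattice of submodules of $M$. By Verdier
duality, it is the same involution as that induced by the real structure of
the de Rham complex $Rj_* \C_U[n]$.

\begin{Prp} {\bf (Reality)} \label{prpreal}
The submodule $N$ satisfies $\overline{N}=N$.
\end{Prp}

To prove this, we describe $N$ by operations which make sense for any sheaf.
We fix $x \in \Lambda$, and let $p$ be the covector $(0,-x)$ over the origin
of $\R^n$, regarded in the usual way as a conormal vector to $\R^n$ in $\C^n$.
Note that $x \neq 0$. The following two facts will be used.

\begin{description}
\item[(i)] For a bounded complex $G$ of sheaves on $\C^n$, let $\mu G$ be its
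microlocalization along $\R^n$. The boundary value morphism for the convex
tube $T$, followed by the spectrum morphism, gives a map
\[ \sigma_G \::\: H^0(T; G) \;\longrightarrow\; H^n(\mu G)_p \:. \]
It is natural in $G$ and is defined for sheaves over any coefficient field.
In particular, it commutes with complex conjugation. For
$G=\Oc^{\mathrm{an}}$, the complex $\mu G$ is concentrated in degree $n$, and
$\mathcal{C}_p = H^n(\mu \Oc^{\mathrm{an}})_p$ is the space of germs of
microfunctions. In this case $\sigma_G$ sends a holomorphic function on $T$ to
the microfunction of its boundary value (see~\cite[Section~11.5]{KS}).

\item[(ii)] The microfunction of a distribution $u$ vanishes at $p$ if and
only if $p$ lies outside the analytic wave front set of $u$ (see~\cite{B}).
If $u$ is homogeneous, this is the case if and only if
$-x \notin \supp \hat{u}$ (see~\cite[Theorem~8.4.18]{H}).
\end{description}

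\begin{proof}[Proof of Proposition~\ref{prpreal}]
Consider the $\D$-linear map
\[ \phi \::\: M \;\longrightarrow\; \Oc^{\mathrm{an}}(T)
\;\longrightarrow\; \mathcal{C}_p \:. \]
By~\eqref{tube}, the elements of $M$ have moderate growth near $\R^n$, so that
their boundary values as hyperfunctions are the distributions $b(g)$. If $g$
is homogeneous, then so is $b(g)$, and by~(ii) we have $\phi(g)=0$ if and only
if $E_g$ vanishes near $x$. As $E_g$ is real analytic on the connected set
$\Lambda$, this is equivalent to $g \in N$. Both $\ker \phi$ and $N$ are
submodules and are therefore spanned by homogeneous elements. Consequently,
\begin{equation} \label{kernel}
N \;=\; \ker \phi\:.
\end{equation}

Now let $M' \subset M$ be any submodule. Choosing a finite resolution of $M'$
by finitely generated projective $\D$-modules, and using that
$\mu \Oc^{\mathrm{an}}$ is concentrated in degree $n$, we get identifications
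\begin{align*}
H^0(T; \Sol M') &\;=\; \Hom_{\D} \big(M', \Oc^{\mathrm{an}}(T)\big) \:, \\
H^n(\mu \Sol M')_p &\;=\; \Hom_{\D}(M', \mathcal{C}_p)\:,
\end{align*}
which are natural in $M'$. Under these identifications, $\sigma_{\Sol M'}$ is
composition with $\sigma_{\Oc^{\mathrm{an}}}$. Let
$q : j_! \C_U \rightarrow \Sol M'$ be the morphism corresponding to the
inclusion $M' \subset M$. Since $T \subset U$, the constant $1$ is a section
of $j_! \C_U$ over $T$, and by the description after~\eqref{SolM},
\[ \phi|_{M'} \;=\; \sigma_{\Sol M'} \big( q(1) \big) \:. \]
In view of~\eqref{kernel}, we have shown that
\begin{equation} \label{criterion}
M' \subset N \qquad \Longleftrightarrow \qquad
\sigma_{\Sol M'} \big( q(1) \big) \;=\; 0\:.
\end{equation}
The section $1$ is real, and $\sigma$ commutes with conjugation. Hence the
condition on the right of~\eqref{criterion} is unchanged if $q$ is replaced by
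its conjugate. Taking $M'=N$ gives $\overline{N} \subset N$. Conjugating once
more gives equality.
\end{proof}

\section{The Hodge Filtration and the Support Estimate} \label{sec5}

The module $M$ underlies the mixed Hodge module $j_* \Q^H_U[n]$. It thus
carries an increasing Hodge filtration $F_\bullet M$ by coherent
$\Oc$-modules, and a finite weight filtration by $\D$-submodules, which we
denote by $M_w$. We work with left modules, normalized such that $\Oc$ has
weight $n$ and its Hodge filtration begins with $F_0 \Oc=\Oc$. We need the
following results of Saito.

\begin{description}
\item[(H1)] The weight filtration is defined over $\Q$, so that
$\overline{M_w}=M_w$. Moreover, $M_{n-1}=0$ and $M_n=\Oc$. The quotient
$M_{n+1}/M_n$ is the intersection cohomology module of $A$, up to a Tate
twist. Thus it is a sum of simple modules whose supports are the irreducible
components of $A$. Outside the singular locus of $A$, one has $M=M_{n+1}$
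(see~\cite[Section~4.5]{S2}).

\item[(H2)] Each $G_w=M_w/M_{w-1}$, with the induced Hodge filtration, is a
polarizable Hodge module of weight $w$. It is semisimple as a $\D$-module and
decomposes, compatibly with the Hodge filtration and the rational structure,
as a finite sum
\[ G_w \;=\; \bigoplus_Z G_{w,Z} \:. \]
Here $Z$ runs over irreducible subvarieties, and all simple summands of
$G_{w,Z}$ have support $Z$. Near a smooth, dense, Zariski open subset
$Z^0 \subset Z$, the module $G_{w,Z}$ is the direct image $i_+ \V$ of a
variation of Hodge structure $\V$ on $Z^0$ of weight $w - \dim Z$
(see~\cite[Section~5]{S1}). If $c=\codim Z$, then in local coordinates
\begin{equation} \label{direct}
F_r (i_+ \V) \;=\; \sum_{\nu \in \mathbb{N}_0^c}
F^{\,c+|\nu|-r}\, \V \otimes \partial^\nu \:,
\end{equation}
where the derivatives are taken in the directions normal to $Z^0$.

\item[(H3)] The Hodge filtration is contained in the filtration by the order
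of the pole,
\[ F_r M \;\subset\; f^{-r-1}\, \Oc \qquad (r \geq 0) \]
(see~\cite[Proposition~0.9]{S3}, and~\cite{MP} for an account with the present
conventions).
\end{description}

As an illustration of the conventions, take for $Z$ a component of $A$ and
$w=n+1$. Then $\V$ has type $(1,1)$, and~\eqref{direct} places the class of
$1/f$ in $F_0$.

\begin{proof}[Proof of Proposition~\ref{prpsupport}]
We let $Q_w$ be the image of $M_w$ in $Q$, and $N_w$ the image of
$N \cap M_w$ in $G_w$. Then
\[ Q_w/Q_{w-1} \;=\; G_w/N_w \:, \]
which is semisimple by~(H2). As the modules $G_{w,Z}$ for different $Z$ have
no simple summand in common, $N_w$ is the direct sum of submodules
$N_{w,Z} \subset G_{w,Z}$. By Proposition~\ref{prpreal} and~(H1), the module
$N_w$ is invariant under conjugation, and hence so is each $N_{w,Z}$.

Combining~(H3) with Lemma~\ref{lemmabasic}~(a), we see that
$F_{k-1}M \subset N$ outside the origin. Since $F_{k-1} G_w$ is the image of
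$F_{k-1} M \cap M_w$, it follows that
\begin{equation} \label{FinN}
F_{k-1}\, G_{w,Z} \;\subset\; N_{w,Z} \qquad
\text{on } \C^n \setminus \{0\}\:.
\end{equation}

Now fix $Z \neq \{0\}$ of codimension $c$. We may assume that
$0 \notin Z^0$. By Kashiwara's equivalence~\cite[Section~1.6]{HTT}, near $Z^0$
we can write $N_{w,Z}=i_+ \V'$ with a flat subbundle $\V' \subset \V$. The
corresponding local system is invariant under conjugation. Moreover,
by~\eqref{direct} and~\eqref{FinN},
\[ F^s \V \;\subset\; \V' \qquad \text{with} \qquad s \;=\; c-k+1 \:. \]
Let $V$ and $V'$ be the fibers at a point of $Z^0$. Then $V$ is a pure Hodge
structure of weight $h = w-n+c$, and
\begin{equation} \label{half}
F^s V + \overline{F^s V} \;\subset\; V' \:.
\end{equation}
The left side of~\eqref{half} is the sum of all Hodge components $V^{e,e'}$
with $e \geq s$ or $e' \geq s$. If $h \geq 2s-1$, every pair with $e+e'=h$ has
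this property, and thus $V'=V$. In that case $G_{w,Z}/N_{w,Z}$ vanishes along
$Z^0$. Because all its simple summands have support $Z$, it vanishes
altogether. We conclude that
\[ G_{w,Z} \;\neq\; N_{w,Z} \qquad \Longrightarrow \qquad
w-n+c \;\leq\; 2\,(c-k+1)-2 \:, \]
and the last inequality is~\eqref{codim}.

It remains to consider the two lowest weights. By~(H1), for $w=n$ the only
support is $Z=\C^n$, and for $w=n+1$ the supports are hypersurfaces. None of
them is the origin, because $n \geq 2$. In both cases $c=w-n$, which
violates~\eqref{codim}. Hence $Q_{n+1}=0$. Finally, by~(H1) the modules $G_w$
with $w \geq n+2$ are supported in the singular locus of $A$.
\end{proof}

This also completes the proof of Theorem~\ref{thmmain}.

\section{Counterexamples in Higher Dimensions} \label{sec6}

A simple counterexample is the product of two wave operators in independent
sets of $2k+2$ and $3$ variables. Its $k^{\text{th}}$ power has a strong
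lacuna by Huygens' principle for the first factor, whereas the second factor
prevents the higher powers from having a lacuna. This uses $2k+5$ variables.
We save one variable by letting the two factors share a null direction.

Let $\zeta=(\zeta_0, \zeta_1, \zeta_2, u, v)$, where $u$ is a scalar and $v$
has $2k$ components. The dual variables are denoted by
$x=(x_0, x_1, x_2, y, z)$. We consider the cubic in $2k+4$ variables
\begin{equation} \label{cubic}
a(\zeta) \;=\; \zeta_0\, \zeta_1\, \zeta_2 - \zeta_2\, u^2
- \zeta_1\, v \cdot v \;=\; \zeta_1\, \zeta_2
\left( \zeta_0 - \frac{u^2}{\zeta_1} - \frac{v \cdot v}{\zeta_2} \right) .
\end{equation}
It is irreducible, being linear in $\zeta_0$ with coprime coefficients. It is
hyperbolic with respect to $\vartheta=(1,1,1,0,0)$, because at
$\zeta=\xi - i t \vartheta$ with $t>0$, each of the three factors on the right
of~\eqref{cubic} has negative imaginary part. Its hyperbolicity cone is one of
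Vinberg's homogeneous cones, and the next lemma is an instance of Gindikin's
formula for their Riesz distributions~\cite{G}. We include the short
computation. Set
\[ \Omega \;=\; \{ x \:|\: x_0>0,\; 4 x_0 x_1 > y^2,\;
4 x_0 x_2 > |z|^2 \}\:. \]

\begin{Lemma} \label{lemmaexample}
On the open convex cone $\Omega$,
\[ E(a^k) \;=\; 0 \qquad \text{and} \qquad
E(a^{k+1}) \;=\; C\, x_0^{-k}\, \big(4 x_0 x_1 - y^2 \big)^{k-\frac{1}{2}} \]
with a constant $C \neq 0$.
\end{Lemma}

\begin{proof}
Let $\zeta$ be real, with all three factors on the right of~\eqref{cubic}
positive. For $l \geq k$,
\[ a(\zeta)^{-l} \;=\; \frac{(\zeta_1 \zeta_2)^{-l}}{(l-1)!}
\int_0^\infty x_0^{l-1}\, e^{-x_0 \zeta_0}\; e^{x_0 u^2/\zeta_1}\;
e^{x_0 |v|^2/\zeta_2}\: dx_0\:. \]
We insert the Gaussian integrals
\begin{align*}
e^{x_0 u^2/\zeta_1} &\;=\; \Big( \frac{\zeta_1}{4 \pi x_0} \Big)^{\frac12}
\int_{\R} e^{-\frac{\zeta_1 y^2}{4 x_0} - y u}\: dy \:, \\
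e^{x_0 |v|^2/\zeta_2} &\;=\; \Big( \frac{\zeta_2}{4 \pi x_0} \Big)^{k}
\int_{\R^{2k}} e^{-\frac{\zeta_2 |z|^2}{4 x_0} - z \cdot v}\: dz \:.
\end{align*}
This leaves the powers $\zeta_1^{1/2-l}$ and $\zeta_2^{k-l}$. For
$\gamma \geq 0$, the function $t^{-\gamma}$ is the Laplace transform of a
positive measure $\chi_\gamma$. It is the Dirac measure if $\gamma=0$, and
otherwise it has the density $r^{\gamma-1}$ on $r>0$, up to a positive factor.
By Tonelli's theorem, $a^{-l}$ is therefore the Laplace transform of the
positive measure
\begin{equation} \label{Rl}
R_l \;=\; C_l\; x_0^{\,l-k-\frac32}\;
\chi_{l-\frac12} \Big( x_1 - \frac{y^2}{4 x_0} \Big)\;
\chi_{l-k} \Big( x_2 - \frac{|z|^2}{4 x_0} \Big)
\end{equation}
on the half space $x_0>0$, where $C_l>0$. Continuing analytically to
$\zeta=t \vartheta + i \xi$ and comparing with~\eqref{Edef}, we find that
$E(a^l)=i^{3l} R_l$. For $l=k$, the last factor in~\eqref{Rl} is a Dirac
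measure, so that $R_k$ is carried by the boundary of $\Omega$. For $l=k+1$,
this factor is constant on $\Omega$, which gives the second formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmsharp}]
First let $n=2k+4$. By Lemma~\ref{lemmaexample}, the open set $\Omega$ lies in
the support of $E(a^{k+1})$ and thus in $K$. Since $W$ is nowhere dense and
contains the boundary of $K$, there is a component $\Lambda \subset K$ of
$\R^n \setminus W$ which meets $\Omega$. The function $E(a^k)$ is real
analytic on $\Lambda$ and vanishes on $\Lambda \cap \Omega$. Hence $\Lambda$
is a strong lacuna of $a^k$. On the other hand, $E(a^{k+1})$ is not a
polynomial on any open subset of $\Omega$, because its square is a non-zero
multiple of $x_0^{-2k} (4 x_0 x_1 - y^2)^{2k-1}$. By Theorem~\ref{thmABG},
$\Lambda$ is not a Petrovsky lacuna.

For $n>2k+4$, we multiply~\eqref{cubic} by $n-2k-4$ new coordinates. Up to a
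constant, the fundamental solution of the $l^{\text{th}}$ power is then the
tensor product of $R_l$ with one copy of $\chi_l$ for each new variable. The
same argument applies with $\Omega$ replaced by
$\Omega \times (0,\infty)^{n-2k-4}$.
\end{proof}

The example explains why the proof of Theorem~\ref{thmmain} stops where it
does. The zero set of~\eqref{cubic} is singular along the cone
\[ Z \;=\; \{ \zeta_2=0,\; v=0,\; \zeta_0 \zeta_1 = u^2 \} \:, \]
which has codimension $2k+2$. At a generic real point of $Z$, the transversal
singularity is that of the wave operator in $2k+2$ variables, whose
$k^{\text{th}}$ power obeys Huygens' principle. In $2k+3$ variables, a stratum
of this codimension is a line, and by Lemma~\ref{lemmaline} it cannot
contribute. With one more variable, the stratum can be a cone over a conic,
and the Petrovsky condition is no longer necessary.

We have considered only scalar operators and integer powers. For a system, the
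entries of the inverse symbol need not generate all poles of first order, so
that Lemma~\ref{lemmabasic}~(a) may fail. For a general real power, conjugation
changes the underlying local system, and Proposition~\ref{prpreal} does not
apply as it stands. We leave these two cases open.

\end{document}
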